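\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\re}{Re}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathscr A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

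\begin{document}
\title{\textbf{Localization in the Ground State of\\ Strongly Disordered Quantum Spin Systems}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Consider the Heisenberg or XXZ model on $\Z^d$ in an i.i.d.\ random field that may take both signs and arbitrarily small values. We show that in every dimension, if the coupling is small compared with the disorder, then almost surely the model has exactly one ground state, and its correlations decay faster than any stretched exponential. The expected entanglement entropy obeys an area law. These properties hold even when the system has no spectral gap. They also hold for an arbitrary weak short-range interaction, once a much smaller random interaction is added to it. The proof is a multiscale analysis of operator inequalities which say that certain local dissipative processes, built from replacement channels, lower the energy. This gives a counterpart, for disordered Hamiltonians, of the almost sure clustering theorem in \cite{NR}.
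\end{abstract}

\section*{Introduction}

An ergodic sequence of quantum channels which collapses to a replacement channel generates a random state on a spin chain, and this state clusters almost surely. Movassagh and Schenker \cite{MS} proved this for matrix algebras, and Nelson and Roon \cite{NR} for finite von Neumann algebras. The latter authors present their clustering theorem as a step towards understanding many-body systems with large on-site disorder. Later work has brought Hamiltonians into this picture \cite{RS25,RS26,EMRS}, and includes a disordered matrix product state that clusters although its parent Hamiltonian is gapless \cite{RS25}. The clustering theorems, however, start from a state in generated form. In a physical model one starts from the Hamiltonian, and the question is whether large on-site disorder forces its ground state to be localized.

The standard model for this question is the spin-$\frac12$ XXZ model in a random field,
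\begin{equation}\label{eqn:xxz}
 H_\omega=\sum_{x\in\Z^d}\omega_x\sigma^3_x+J\sum_{\langle xy\rangle}\left(\sigma_x^1\sigma_y^1+\sigma_x^2\sigma_y^2+\Delta\sigma_x^3\sigma_y^3\right).
\end{equation}
For $\Delta=1$ this is the Heisenberg model. It also describes interacting hard-core bosons in a random potential, and when the field takes both signs the bosons have positive density. For small $J$ one expects a ground state that is localized and gapless, as in the \emph{Bose glass} of \cite{FWGF}. The difficulty is that, however small $J$ is, the coupling dominates the field on arbitrarily large regions. Our first main result establishes the expected behavior in all dimensions. Below, $M_X$ is the algebra of observables in a finite set $X$, and $S$ is the von Neumann entropy.

\begin{thmx}[{Theorem~\ref{thm:xxz}}]\label{thmx:A}
Let $d\geq1$ and $\Delta\in\mathbb R$, and let the $\omega_x$ be i.i.d.\ with a bounded density supported in $[-1,1]$. For all sufficiently small $|J|$, the following hold for the Hamiltonian (\ref{eqn:xxz}).
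\begin{enumerate}[label=(\arabic*)]
\item Almost surely there is exactly one ground state $\Psi_\omega$ on the quasi-local algebra.
\item There are a constant $C=C(d)$ and random variables $r_x$, with $\sup_x\E[r_x^n]<\infty$ for every $n$, such that almost surely
\[
 |\Psi_\omega(ab)-\Psi_\omega(a)\Psi_\omega(b)|\leq |X|\,e^{-D/(\log D)^C}\|a\|\|b\|\qquad\qquad a\in M_X,\ b\in M_Y,
\]
whenever $D:=\dist(X,Y)\geq\max_{x\in X}r_x$.
\item There is a constant $C'$ such that $\E[S(\Psi_\omega|_{M_\Lambda})]\leq C'|\partial\Lambda|$ for every finite $\Lambda\subset\Z^d$.
\end{enumerate}
Moreover, if $0$ is an interior point of the support of $\omega_0$, then almost surely $\Psi_\omega$ has no spectral gap.
\end{thmx}

Uniqueness makes $\Psi_\omega$ translation covariant in the sense of \cite{NR}. It also makes it invariant under rotations about the third axis, so (2) excludes off-diagonal long-range order.

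Several neighboring results are known. If the on-site gaps are bounded below uniformly, then uniqueness and clustering follow from perturbation theory \cite{Yar}. For $d=1$ and $\Delta=0$ the model reduces to free fermions \cite{KP}. For the ferromagnetic Ising model in a random transverse field, correlation inequalities and percolation methods give localization in the ground state \cite{CKP,Kle}. With interactions, localization has also been proved for a fixed number of particles \cite{AW09,CS}, for excitations above the fully polarized ground state of the XXZ chain \cite{BW,EKS,EK}, and for the ground state of a quasi-periodic chain \cite{Mas}. For strongly disordered chains, Imbrie \cite{Imb} treats all eigenstates under an assumption on level statistics, and \cite{DGHP} proves the absence of normal conduction. To our knowledge, Theorem~\ref{thmx:A} is the first proof of localization in the ground state of (\ref{eqn:xxz}) in its gapless regime at positive density for $d\geq2$.

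The off-diagonal matrix elements of (\ref{eqn:xxz}) can be given a common sign, but we use this for only one estimate. Our second main result applies to interactions with no sign structure and no symmetry. A \emph{Pauli string} is a product $p$ of Pauli matrices over a nonempty finite set $X_p$.

\begin{thmx}[{Theorem~\ref{thm:generic}}]\label{thmx:B}
Let the $\omega_x$ be as in Theorem~\ref{thmx:A} and fix $K\geq 2d+3$. Let $t_p$, indexed by the Pauli strings, be uniform on $[-1,1]$ and independent of each other and of the field. For all sufficiently small $\lambda>0$ and every deterministic interaction $V$ with $\sup_x\sum_{X\ni x}e^{\diam X}\|V_X\|\leq\lambda/2$, conclusions (1)--(3) of Theorem~\ref{thmx:A} hold for
\begin{equation}\label{eqn:generic}
 \sum_x\omega_x\sigma_x^3+\sum_XV_X+\lambda^K\sum_p e^{-K|X_p|(1+\diam X_p)}\,t_p\,p .
\end{equation}
\end{thmx}

Both theorems come from a general criterion. Its hypotheses, stated in Section~\ref{subsec:hyp}, are that the interaction is weak (H1), that small on-site gaps are unlikely (H2), and that a box is unlikely to contain a localized excitation of extremely small energy (H3). The last of these plays the role of the Wegner estimate, and it concerns only the bottom of the spectrum.

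\begin{thmx}[{Theorem~\ref{thm:main}}]\label{thmx:C}
Let $H_\omega$ be a random interaction on $\Z^d$ satisfying (H1)--(H3). Then conclusions (1)--(3) of Theorem~\ref{thmx:A} hold. Moreover, almost surely there are a product vector $\xi$ and finite-depth unitary circuits $\alpha^{(r)}$ of range $r\in\mathbb N$ such that
\[
 |\Psi_\omega(a)-\ip{\xi}{\alpha^{(r)}(a)\xi}|\leq|X|\,e^{-r/(\log r)^C}\|a\|\qquad\qquad a\in M_X,\ r\geq\max_{x\in X}r_x .
\]
\end{thmx}

Our principal tool is a \emph{cooling condition}, which we study in Section~\ref{sec:cool}. It says that some local dissipative process lowers the energy at rate at least $\gamma$ whenever a given site is excited, up to an error $\eps$. Like the contraction hypothesis of \cite{NR}, it improves under iteration: if $\eps$ is below a fixed power of $\gamma$, then a circuit of larger range makes the error exponentially smaller (Theorem~\ref{thm:improve}). The range this requires is far below $1/\gamma$, which is the length one would get from a spectral gap $\gamma$ and Lieb--Robinson bounds. A resonant region can therefore be isolated to an accuracy much finer than its own gap, and then a replacement channel cools it too (Proposition~\ref{prop:fill}). In Section~\ref{sec:random} we alternate these two steps, and in Section~\ref{sec:app} we verify (H3) for the models above.

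The induction on scales follows the multiscale analysis of Fr\"ohlich and Spencer \cite{FS}, with a decomposition into isolated islands as in \cite{DRS}. The circuits perform local Schrieffer--Wolff rotations in the spirit of \cite{DFFR,BHM}, and the exact rotation of resonant regions is as in \cite{Imb}. The ground state inequality was used to certify local expectation values in \cite{FFS}.

Our decay rate falls short of exponential by a power of a logarithm. We also do not know whether the last sum in (\ref{eqn:generic}) can always be omitted, and we make no claim about states of positive energy density.

\tableofcontents

\section{Preliminaries}

\subsection{Interactions and circuits}

Distances in $\Z^d$ are measured in the supremum norm. We write $X^r:=\{y\colon\dist(y,X)\leq r\}$, $B(x,r):=\{x\}^r$, and $\partial\Lambda:=\Lambda\cap(\Z^d\setminus\Lambda)^1$. Fix $m\geq2$. For finite $X$ let $\cH_X:=\bigotimes_{x\in X}\mathbb C^m$ and $M_X:=B(\cH_X)$, and let $\A$ be the inductive limit C*-algebra.

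An \textbf{interaction} $H$ is a countable family of self-adjoint \emph{terms} $h_i\in M_{X_i}$, each given together with a finite set $X_i$. Its \emph{range} is $\sup_i\diam X_i$, and
\[
 \|H\|_\mu:=\sup_x\sum_{i\colon x\in X_i}e^{\mu\diam X_i}\|h_i\|.
\]
We always have $\|H\|_0<\infty$, so that $[H,a]:=\sum_i[h_i,a]$ is defined for local $a$. The sum of two interactions is the union of the two families. We write $H\equiv H'$ if the commutators agree, and $H_\Lambda$ for the sum of the terms with $X_i\subset\Lambda$.

A state $\Psi$ on $\A$ is a \textbf{ground state} of $H$ if $\Psi(a^*[H,a])\geq0$ for all local $a$. Weak* limit points of finite volume ground states are ground states, so these always exist (see \cite[Section 6.2.7]{BR}). For a self-adjoint matrix $K$, we let $\gap(K)$ be the difference between its two lowest eigenvalues, counted with multiplicity.

A \emph{layer of width $r$} is an automorphism $a\mapsto U^*aU$ of $\A$, where $U$ is a formal product of unitaries, called \emph{gates}, supported on pairwise disjoint sets of diameter at most $r$. A \textbf{circuit of range $r$} is a finite composition $\alpha$ of layers whose widths add up to at most $r$. Then $\alpha^{\pm1}(M_X)\subset M_{X^r}$. We let $\alpha(H)$ be the interaction with terms $\alpha(h_i)\in M_{X_i^r}$, so that
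\begin{equation}\label{eqn:spread}
 [\alpha(H),\alpha(a)]=\alpha([H,a])\qquad\text{and}\qquad\|\alpha(H)\|_0\leq(2r+1)^d\|H\|_0.
\end{equation}

\subsection{The reference vector}

Fix unit vectors $\xi_x\in\mathbb C^m$, and write $\xi_X:=\bigotimes_{x\in X}\xi_x$ and $\xi:=\xi_{\Z^d}$. Let $\cH$ be the Hilbert space generated by $\A\xi$, and let $Q$ be the projection onto $\xi^\perp$. We identify $\cH_X$ with $M_X\xi\subset\cH$ and say that its vectors are \emph{supported} in $X$. Let $P_X\in M_X$ be the projection onto $\xi_X$, and put $Q_X:=1-P_X$ and $Q_x:=Q_{\{x\}}$. Note that $Q_X\leq\sum_{x\in X}Q_x$.

The failure of $\xi$ to be an eigenvector of $H$ is measured by the vectors
\[
 v_X(H):=[Q_X,H]\xi=Q_X\sum_{i\colon X_i\cap X\neq\varnothing}h_i\xi .
\]
For any ordering of $X$ one has $Q_X=\sum_{x\in X}P_{\{y\in X\colon y<x\}}Q_x$. Since $Q_xh_i\xi=0$ when $x\notin X_i$, it follows that
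\begin{equation}\label{eqn:defect}
 Q_yv_X(H)=Q_Xv_y(H)\qquad\text{and}\qquad v_X(H)=\sum_{x\in X}P_{\{y\in X\colon y<x\}}v_x(H).
\end{equation}

A shell in the reference state separates its inside from its outside. To be precise, let $H_0$ have range at most $R\in\mathbb N$, let $Z$ be finite, and let $P:=P_{Z^R\setminus Z}$. The sum $h$ of the terms of $H_0$ that meet $Z$ lies in $M_{Z^R}$, so $PhP=K_ZP$ for a unique $K_Z\in M_Z$. If $G$ is a constant plus a sum of terms of $H_0$ in a finite volume, and includes all terms that meet $Z$, then
\begin{equation}\label{eqn:shell}
 PGP=(K_Z+G')P
\end{equation}
with $G'$ self-adjoint and supported outside $Z^R$. Also, $[H_0,a]=[K_Z,a]$ whenever $a\in M_X$ and $X^R\subset Z$.

\section{Cooling Conditions}\label{sec:cool}

This section is deterministic. Each statement involves a parameter $\Gamma\geq2$. We write $s\lesssim t$ if $s\leq\Gamma^Ct$ for an exponent $C$ depending only on $d$, and we write $O(t)$ for any quantity of norm $\lesssim t$.

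\subsection{Cold sites}

A \emph{column} over $M_X$ is a finite family $A=(A_j)$ in $M_X$. We put $A^*bA:=\sum_jA_j^*bA_j$, $\|A\|:=\|A^*A\|^{1/2}$, and
\[
 \cL_A(H):=\re\sum_jA_j^*[H,A_j].
\]
For a self-adjoint operator $G$ this reads $\cL_A(G)=A^*GA-\frac12(A^*AG+GA^*A)$. Thus $\cL_A(H)$ is the rate of change of the energy under the Lindblad generator with jump operators $A_j$. It is additive under concatenation of columns, and $\|\cL_A(H)\|\leq2|X|\|H\|_0\|A\|^2$.

\begin{define}
A site $x$ is \textbf{$(R,\gamma,\eps)$-cold} for $H$ if there is a column $A$ over $M_{B(x,R)}$ with $\|A\|\leq1$ and
\[
 \cL_A(H)+\gamma(Q_x+A^*A)\leq\eps .
\]
We call $A$ a \emph{cooling column} at $x$.$\hfill\blacksquare$
\end{define}

The condition persists if $R$ or $\eps$ is increased or $\gamma$ is decreased. It implies that every ground state satisfies
\begin{equation}\label{eqn:gs}
 \Psi(Q_x)\leq\eps/\gamma .
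\end{equation}

\begin{exmp}\label{exmp:reset}
Let $K\in M_Z$ be self-adjoint, with an orthonormal eigenbasis $\phi_0,\phi_1,\ldots$ ordered by increasing eigenvalue. The operators $\kb{\phi_0}{\phi_i}$ are Kraus operators for the channel that replaces every state by $\phi_0$. The column $F:=(\kb{\phi_0}{\phi_i})_{i\geq1}$ satisfies
\[
 F^*F=1-\kb{\phi_0}{\phi_0}\qquad\text{and}\qquad\cL_F(K)\leq-\gap(K)F^*F .
\]
In particular, suppose $H=\sum_xh_x+V$, where $h_x\in M_{\{x\}}$ has lowest eigenvector $\xi_x$. Then every site with $\gap(h_x)\geq2\gamma$ is $(0,\gamma,2\|V\|_0)$-cold.$\hfill\blacksquare$
\end{exmp}

\begin{lem}\label{lem:vector}
Let $G\geq0$ be a bounded operator, $q$ a projection, and $A$ a column such that $\cL_A(G)+\gamma(q+A^*A)\leq\eps$, where $0<\gamma\leq1$. Then for every vector $u$,
\[
 \|qu\|+\|Au\|\leq2\gamma^{-1}\left(\eps^{1/2}\|u\|+\|AGu\|\right).
\]
\end{lem}
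\begin{proof}
Since $A^*GA\geq0$, we have
\[
 \gamma\|qu\|^2+\gamma\|Au\|^2\leq\eps\|u\|^2+\|Au\|\|AGu\|\leq\eps\|u\|^2+\frac\gamma2\|Au\|^2+\frac1{2\gamma}\|AGu\|^2 ,
\]
and the claim follows by rearranging.
\end{proof}

The next lemma shows that in a cold region $\xi$ is nearly an eigenvector, and that the equation of first order perturbation theory has a local approximate solution.

\begin{lem}\label{lem:solve}
Let $H_0$ have range at most $R\in\mathbb N$, and let $X$ be finite, with $R,\diam X,\|H_0\|_0\leq\Gamma$. Suppose that each $x\in X^{5R}$ is $(R,\Gamma^{-1},\delta^2)$-cold for $H_0$, with cooling column $A_x$, where $0<\delta\leq1$.
\begin{enumerate}[label=(\arabic*)]
\item For $x\in X^{4R}$ one has $\|v_x(H_0)\|\lesssim\delta$ and $\|A_xP_{B(x,R)}\|\lesssim\delta$.
\item For every $\phi\perp\xi$ supported in $X$ there is a skew-adjoint $S\in M_{X^R}$ with
\[
 \|S\|\lesssim\|\phi\|\qquad\text{and}\qquad\|[H_0,S]\xi-\phi\|\lesssim\delta^{1/2}\|\phi\|.
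\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Lambda:=X^{7R}$, and let $G$ be $(H_0)_\Lambda$ minus its lowest eigenvalue. Then $\|G\|\lesssim1$, and Lemma~\ref{lem:vector} gives
\begin{equation}\label{eqn:vec}
 \|Q_xu\|+\|A_xu\|\lesssim\delta\|u\|+\|A_xGu\|\qquad\qquad x\in X^{5R},\ u\in\cH_\Lambda .
\end{equation}

\noindent\textbf{(1):} By (\ref{eqn:vec}), a unit vector in the kernel of $G$ is within $O(\delta)$ of a unit vector of the form $\psi=\xi_{X^{5R}}\otimes\chi$, and $\|G\psi\|,\|A_x\psi\|\lesssim\delta$. For $x\in X^{4R}$ we have $\|v_x(H_0)\|=\|Q_xG\psi\|$ and $\|A_xP_{B(x,R)}\|=\|A_x\psi\|$.\\

\noindent\textbf{(2):} Assume $\|\phi\|=1$. Put $f:=\phi\otimes\xi_{X^{5R}\setminus X}\otimes\chi$ and $u:=(G+\delta)^{-1}f$. Since $\delta\|u\|\leq1$ and $\|Gu\|\leq1$, (\ref{eqn:vec}) gives $\|Q_{X^R}u\|\lesssim1$. As $f=Q_{X^R}f$, we get $\delta\|u\|^2\leq\ip uf\lesssim1$, and hence
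\[
 \|Gu-f\|=\delta\|u\|\lesssim\delta^{1/2}.
\]
For $x\in X^{3R}\setminus X^R$ we have $\|A_xf\|\lesssim\delta$ by part (1), so (\ref{eqn:vec}) now gives $\|Q_xu\|\lesssim\delta^{1/2}$. Therefore $u':=P_{X^{3R}\setminus X^R}u$ also satisfies $\|Gu'-f\|\lesssim\delta^{1/2}$.

Apply (\ref{eqn:shell}) with $Z:=X^{2R}$. After moving a constant into $G'$, it reads $PGP=(K+G')P$ with $\ip{\xi_Z}{K\xi_Z}=0$. Write $\psi=\xi_Z\otimes\zeta$, so that $f=\phi\otimes\zeta$. The two summands of $PG\psi=K\xi_Z\otimes\zeta+\xi_Z\otimes G'\zeta$ are orthogonal, so $\|K\xi_Z\|,\|G'\zeta\|\lesssim\delta$. Let $s_0\in\cH_Z$ be the partial inner product of $u'$ with $\zeta$. It is supported in $X^R$. Taking the partial inner product of $Gu'-f$ with $\zeta$ gives
\[
 \|Ks_0-\phi\|\leq\|Gu'-f\|+\|G'\zeta\|\|u\|\lesssim\delta^{1/2}.
\]
Put $s:=Q_{X^R}s_0$. Then $\|s\|\leq\|Q_{X^R}u\|\lesssim1$ and $\|K(s_0-s)\|\leq\|u\|\|K\xi_Z\|\lesssim\delta^{1/2}$. The operator $S:=\kb{s}{\xi_{X^R}}-\kb{\xi_{X^R}}{s}$ has the required properties, because $[H_0,S]\xi=[K,S]\xi=Ks-SK\xi$.
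\end{proof}

\subsection{Improving the error}

\begin{thm}\label{thm:improve}
There is an integer $C_0=C_0(d)\geq12$ with the following property. Let $R,\rho\in\mathbb N$ satisfy $C_0R\leq\rho\leq\Gamma$, and put $\mu:=R^{-1}\log\Gamma$ and $\eps:=\Gamma^{-C_0}$. Let $H=H_0+H_1$, where $H_0$ has range at most $R$, $\|H_0\|_0\leq\Gamma$, and $\|H_1\|_\mu\leq\eps$. Let $\cG$ be a set of $(R,\Gamma^{-1},\eps)$-cold sites for $H$.

Then there is a circuit $\beta$ of range $C_0\rho$ such that every $z$ with $B(z,4\rho)\subset\cG$ is
\[
 (2\rho,\ \eps^{1/4},\ e^{-\mu\rho/2})\text{-cold for }\beta(H).
\]
The circuit has $9^d$ layers, and each of its gates satisfies $\|U-1\|\leq\eps^{1/4}$.
\end{thm}
\begin{proof}
The sites of $\cG$ are $(R,\Gamma^{-1},\delta^2)$-cold for $H_0$, for some $\delta$ with $\eps^{1/2}\leq\delta\lesssim\eps^{1/2}$. The finitely many exponents hidden below do not depend on $C_0$. By taking $C_0$ large we may therefore assume that every quantity shown to be $O(\delta^{1/2})$ is at most $(2\Gamma)^{-1}$, and that every quantity shown to be $O(\delta)$ is at most $\eps^{1/4}$. Note that $e^{\mu R}=\Gamma\lesssim1$. Put
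\[
 \eta:=e^{-\mu\rho}\leq\Gamma^{-C_0}\qquad\text{and}\qquad\cG^*:=\{x\colon B(x,2\rho)\subset\cG\}.
\]
Lemma~\ref{lem:solve} applies to every set of diameter at most $\rho$ that meets $\cG^*$. We will consider interactions of the form
\begin{equation}\label{eqn:form}
 H'=H_0+H_1',\qquad\text{where $H_1'$ has range at most $\rho$ and }\|H_1'\|_\mu\lesssim\delta .
\end{equation}
The first two steps make $\xi$ an eigenvector on $\cG^*$ up to $O(\eta)$. The third step uses this to improve the cooling condition.\\

\noindent\textbf{Step 1: one gate.} Let $H'$ be as in (\ref{eqn:form}), and let $T\subset\cG^*$ be nonempty with $\diam T\leq\rho$. For $b\in M_{T^{3\rho}}$ define the norm
\[
 |b|_*:=\min\Big\{\sum_Xe^{\mu\diam X}\|b_X\|\colon b=\sum_Xb_X,\ b_X\in M_X\Big\},
\]
where $X$ runs over the subsets of $T^{3\rho}$ that meet $T$. For a vector $\phi\perp\xi$ supported in $T^{3\rho}$, define $|\phi|_*$ in the same way, using vectors $\phi_X\perp\xi$ supported in $X$. Then $|Qb\xi|_*\leq|b|_*$. Since diameters of overlapping sets are subadditive, we also have $|[b,b']|_*\leq2|b|_*|b'|_*$.

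For skew-adjoint $S\in M_{T^{2\rho}}$ put $W(S):=e^{-S}[H',e^S]$. This is the change in $H'$ under conjugation by $e^S$, and it is a self-adjoint element of $M_{T^{3\rho}}$. We claim that $S$ can be chosen so that
\begin{equation}\label{eqn:gate}
 |S|_*\lesssim\delta,\qquad|W(S)|_*\lesssim\delta,\qquad\|v_T(H')+QW(S)\xi\|\leq\eta .
\end{equation}

By taking partial traces, an optimal decomposition of $S$ may be chosen with all $X\subset T^{2\rho}$. Hence $|[H_0,S]|_*\lesssim|S|_*$ and $|[H_1',S]|_*\lesssim\delta|S|_*$. Expanding $W(S)$ in iterated commutators, we obtain
\begin{equation}\label{eqn:lip}
 |W(S)-W(S')-[H_0,S-S']|_*\lesssim(\delta+t)|S-S'|_*\qquad\text{if }|S|_*,|S'|_*\leq t\leq1 .
\end{equation}
Next, given $\phi$, take an optimal decomposition and let $\phi^{\rm far}$ be the sum of the pieces with $\diam X>\rho$. Apply Lemma~\ref{lem:solve}.(2) to $-\phi_X$ for each of the other pieces, and add the resulting operators. The error for the piece $\phi_X$ is supported in $X^{2R}$. We thus get a skew-adjoint $\sigma(\phi)\in M_{T^{2\rho}}$ with
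\begin{equation}\label{eqn:linear}
 |\sigma(\phi)|_*\lesssim|\phi|_*,\qquad|\phi-\phi^{\rm far}+Q[H_0,\sigma(\phi)]\xi|_*\lesssim\delta^{1/2}|\phi|_*,\qquad\|\phi^{\rm far}\|\leq\eta|\phi|_* .
\end{equation}

Let $\phi_0:=v_T(H')=v_T(H_0)+v_T(H_1')$. By (\ref{eqn:defect}) and Lemma~\ref{lem:solve}.(1), the first summand is a sum over $x\in T$ of vectors of norm $O(\delta)$ supported in $B(x,R)$. The second has $|\cdot|_*$-norm at most $|T|\|H_1'\|_\mu$. Hence $|\phi_0|_*\lesssim\delta$. Set $S_0:=0$ and
\[
 S_{n+1}:=S_n+\sigma(\phi_n),\qquad\phi_{n+1}:=\phi_n-\phi_n^{\rm far}+Q\big(W(S_{n+1})-W(S_n)\big)\xi .
\]
Suppose that $|\phi_j|_*\leq2^{-j}|\phi_0|_*$ for $j\leq n$. Then $|S_n|_*,|S_{n+1}|_*\lesssim\delta$, so (\ref{eqn:lip}) and (\ref{eqn:linear}) give $|\phi_{n+1}|_*\lesssim\delta^{1/2}|\phi_n|_*$, with exponents independent of $n$. The supposition therefore holds for all $n$, and $S_n$ converges to some $S$. Finally,
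\[
 v_T(H')+QW(S_n)\xi=\phi_n+\sum_{j<n}\phi_j^{\rm far},
\]
and letting $n\to\infty$ proves (\ref{eqn:gate}).\\

\noindent\textbf{Step 2: the circuit.} We claim that there is a circuit $\beta$ with the stated range and gates such that
\begin{equation}\label{eqn:step2}
 \beta(H)\equiv H'+E,\qquad\|E\|_0\lesssim\eta,\qquad\|v_y(H')\|\lesssim\eta\quad\forall y\in\cG^*,
\end{equation}
where $H'$ is as in (\ref{eqn:form}).

To begin, write $H=H'+E$, where $E$ consists of the terms of diameter greater than $\rho$. Tile $\Z^d$ by cubes with $\rho^d$ sites, and color the cubes according to their position modulo $9$. Fix a color, and let $T$ run over the nonempty intersections of $\cG^*$ with cubes of that color. The sets $T^{3\rho}$ are disjoint. The gates $e^{S_T}$ from Step 1 therefore form a layer $\beta_1$ of width $5\rho$, no term of $H'$ meets two gates, and
\[
 \beta_1(H')\equiv H'+\sum_TW(S_T).
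\]
Decompose each $W(S_T)$ optimally into self-adjoint pieces. Add the pieces of diameter at most $\rho$ to $H'$, and call the result $H''$. It is again of the form (\ref{eqn:form}). The other pieces have $\|\cdot\|_0$-norm at most $\eta$, and we add them to $\beta_1(E)$, whose norm is $O(\eta)$ by (\ref{eqn:spread}).

If $y$ lies in no $T^{3\rho}$, then $v_y(H'')=v_y(H')$. If $y\in T^{3\rho}$, then (\ref{eqn:gate}) and (\ref{eqn:defect}) give
\[
 v_y(H'')=v_y(H')-Q_yv_T(H')+O(\eta)=P_Tv_y(H')+O(\eta).
\]
So $\|v_y\|$ never increases by more than $O(\eta)$, and it becomes $O(\eta)$ when $y\in T$. Repeating this for each of the $9^d$ colors proves (\ref{eqn:step2}).\\

\noindent\textbf{Step 3: the cooling columns.} Let $H'$ be as in (\ref{eqn:step2}), and let $x$ be a site with $B:=B(x,R)\subset\cG^*$. Let $A_x$ be the given cooling column at $x$, multiplied on the right by $Q_B$. By Lemma~\ref{lem:solve}.(1) this changes the column by $O(\delta)$, so
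\[
 Y_x:=\cL_{A_x}(H')+\Gamma^{-1}(Q_x+A_x^*A_x)\leq O(\delta).
\]
We now show that the error $O(\delta)$ is incurred only if there are excitations near $x$.

Write $P_r:=P_{B(x,r)}$ for $2R\leq r\leq\rho$, and let $h$ be the sum of the terms of $H'$ that meet $B$. Since $A_xP_r=0$, we have
\[
 Y_xP_r=-\tfrac12A_x^*A_xQ_BhP_r\qquad\text{and}\qquad P_rY_xP_r=0 .
\]
The terms of $h$ that are not contained in $B(x,r)$ have diameter greater than $r-R$. So they belong to $H_1'$, and their sum $h'$ has norm $O(\delta e^{-\mu r})$. Also $\|Q_B(h-h')P_r\|=\|Q_B(h-h')\xi\|$. Hence
\[
 t_r:=\|Y_xP_r\|\leq\|v_B(H')\|+2\|h'\|\lesssim\eta+\delta e^{-\mu r}.
\]
Put $\Pi:=1-P_{2R}$, and split the identity into the orthogonal projections $\Pi$, $P_r-P_{r+1}$ for $2R\leq r<\rho$, and $P_\rho$. The Cauchy--Schwarz inequality gives
\[
 Y_x\leq\Pi Y_x\Pi+\sum_{r=2R}^{\rho-1}t_r(\Pi+P_r-P_{r+1})+t_\rho .
\]
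Since $\Pi\leq\sum_{|y-x|\leq2R}Q_y$ and $P_r-P_{r+1}\leq\sum_{|y-x|=r+1}Q_y$, we conclude that
\begin{equation}\label{eqn:homog}
 Y_x\leq O(\delta)\sum_{y\in B(x,\rho)}e^{-\mu|y-x|}Q_y+O(\eta).
\end{equation}

Now let $B(z,4\rho)\subset\cG$ and put $w(x):=e^{-\mu|x-z|}$. Multiply (\ref{eqn:homog}) by $w(x)$ and sum over $x\in B(z,\rho)$. We have $w(x)e^{-\mu|y-x|}\leq w(y)$, and $w(y)\leq\eta$ outside $B(z,\rho)$. Therefore
\[
 \sum_{x\in B(z,\rho)}w(x)Y_x\leq\frac1{2\Gamma}\sum_{y\in B(z,\rho)}w(y)Q_y+O(\eta),
\]
and the sum on the right is absorbed by the terms $\Gamma^{-1}w(x)Q_x$ on the left. With $n:=|B(z,\rho)|$, let $A$ be the concatenation of the columns $(w(x)/n)^{1/2}A_x$. Then $\|A\|\leq1$ and
\[
 \cL_A(\beta(H))+\frac1{2n\Gamma}(Q_z+A^*A)\leq O(\eta),
\]
where we also used $\|E\|_0\lesssim\eta$. For large $C_0$ the right side is at most $\eta^{1/2}$, and $2n\Gamma\leq\eps^{-1/4}$.
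\end{proof}

\subsection{Resonant regions}

We next consider a region $Z$ that is surrounded by a cold shell. Nothing is assumed about the sites of $Z$ itself.

\begin{prop}\label{prop:fill}
Let $H=H_0+H_1$, where $H_0$ has range at most $R\in\mathbb N$ and $\|H_1\|_0\leq\delta^2\leq1$. Let $Z$ be finite, with $R,\diam Z,\|H_0\|_0\leq\Gamma$. Suppose that each site of $Z^R\setminus Z$ is $(R,\Gamma^{-1},\delta^2)$-cold for $H$. Let $K_Z$ be as in (\ref{eqn:shell}), with eigenbasis $\phi_0,\phi_1,\ldots$ as in Example~\ref{exmp:reset}.
\begin{enumerate}[label=(\arabic*)]
\item Let $\Lambda\supset Z^{3R}$ have diameter at most $7\Gamma$. Take a sum of terms of $H_0$ supported in $\Lambda$ that includes all terms meeting $Z^{2R}$, and let $G$ be this sum minus its lowest eigenvalue. Then there is a unit vector $\zeta\in P_{Z^R\setminus Z}\cH_{\Lambda\setminus Z}$ such that the vectors $\psi_i:=\phi_i\otimes\zeta$ satisfy
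\[
 \ip{\psi_0}{G\psi_0}\lesssim\delta^2\qquad\text{and}\qquad\ip{\psi_1}{G\psi_1}\leq\gap(K_Z)+O(\delta^2).
\]
\item Put $q:=1-\kb{\phi_0}{\phi_0}\in M_Z$. If $\gap(K_Z)\geq\Gamma^{-1}$, then there is a column $A$ over $M_{Z^{2R}}$ with $\|A\|\leq1$ and
\[
 \cL_A(H)+\Gamma^{-C_1}(q+A^*A)\leq\Gamma^{C_1}\delta ,
\]
where $C_1$ depends only on $d$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $P:=P_{Z^R\setminus Z}$. The sites of the shell are $(R,\Gamma^{-1},O(\delta^2))$-cold for $H_0$. Let $A_x$ be their cooling columns.\\

\noindent\textbf{(1):} Let $\psi$ be a unit vector with $G\psi=0$. Lemma~\ref{lem:vector} gives $\|(1-P)\psi\|\lesssim\delta$, so
\[
 \ip{P\psi}{GP\psi}=\ip{(1-P)\psi}{G(1-P)\psi}\lesssim\delta^2 .
\]
If $\|P\psi\|\geq\frac12$, it follows that the lowest eigenvalue of $PGP$ on the range of $P$ is $O(\delta^2)$. Otherwise $1\lesssim\delta$, and the same holds because $\|G\|\lesssim1$. In view of (\ref{eqn:shell}), we may take $\zeta$ to be a lowest eigenvector of $G'$ in the range of $P$.\\

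\noindent\textbf{(2):} Apply part (1) with $\Lambda=Z^{3R}$, so that $\|G\psi_0\|\lesssim\delta$. Let $F$ be the column of Example~\ref{exmp:reset} for $K_Z$, and put $Y:=\cL_F(H_0)+(2\Gamma)^{-1}q\in M_{Z^R}$. Split the identity into the projections $\Pi_0:=(1-q)P$, $\Pi_1:=qP$, and $\Pi_2:=1-P$. The first is a minimal projection of $M_{Z^R}$, and $F\psi_0=0$, so
\[
 \|Y\Pi_0\|=\|Y\psi_0\|=\tfrac12\|qG\psi_0\|\lesssim\delta .
\]
Since $P\cL_F(H_0)P=\cL_F(K_Z)P$, we have $\Pi_1Y\Pi_1\leq-(2\Gamma)^{-1}\Pi_1$. Also,
\[
 \Pi_1Y\Pi_2+\Pi_2Y\Pi_1\leq(2\Gamma)^{-1}\Pi_1+2\Gamma\|Y\|^2\Pi_2 .
\]
Thus $Y\leq t\Pi_2+O(\delta)$ with $t:=1+\|Y\|+2\Gamma\|Y\|^2\lesssim1$. Multiply this by $\theta:=(t\Gamma)^{-1}$, and add the cooling inequalities for all sites of the shell. As $\Pi_2\leq\sum_xQ_x$, we obtain
\[
 \theta\cL_F(H_0)+\sum_x\cL_{A_x}(H_0)+\frac\theta{2\Gamma}q+\frac1\Gamma\sum_xA_x^*A_x\leq O(\delta).
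\]
Recall that $F^*F=q$. It remains to concatenate $\theta^{1/2}F$ with the $A_x$, divide the resulting column by $|Z^R|^{1/2}$, and replace $H_0$ by $H$ at a cost $O(\delta^2)$.
\end{proof}

\section{Random Interactions}\label{sec:random}

\subsection{The hypotheses}\label{subsec:hyp}

Let $(\Omega,\P)$ be a probability space, and let $H=\sum_xh_x+V$, where $V=\sum_XV_X$ and the terms $h_x\in M_{\{x\}}$ and $V_X\in M_X$ are self-adjoint random variables. We call $H$ a \textbf{random interaction} if the collections of terms supported in pairwise disjoint subsets of $\Z^d$ are independent. We let $\xi_x$ be a lowest eigenvector of $h_x$.

\begin{define}\label{def:soft}
Let $\Lambda=B(x,L)$, and let $G$ be $H_\Lambda$ minus its lowest eigenvalue. We say that $\Lambda$ has a \textbf{soft mode} if there are a set $Y\subset\Lambda$ with $|Y|\leq L^{1/10}$ and $\diam Y\leq L^{7/10}$, a contraction $a\in M_Y$, and unit vectors $\psi_0,\psi_1$ in some representation of $M_\Lambda$, such that
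\[
 \ip{\psi_i}{G\psi_i}\leq e^{-L^{5/6}}\quad(i=0,1),\qquad\|a\psi_0-\psi_1\|\leq\tfrac1{10},\qquad\|a^*\psi_0\|\leq\tfrac1{10}.\tag*{$\blacksquare$}
\]
\end{define}

One can restrict to the subrepresentation generated by $\psi_0$ and $\psi_1$. So this is a closed condition on $H_\Lambda$, and it defines an event. Our hypotheses involve positive constants $b_0,q_0,\lambda_0$, which depend only on $d$ and are fixed below. We assume that for some $0<\lambda\leq\lambda_0$ and all $x\in\Z^d$:
\begin{enumerate}[label=(H\arabic*)]
\item $\|h_x\|\leq1$ and $\|V\|_1\leq\lambda$ almost surely;
\item $\P[\gap(h_x)<\lambda^{b_0}]\leq|\log\lambda|^{-q_0}$;
\item $\P[B(x,L)\text{ has a soft mode}]\leq e^{-(\log L)^2}$ for all integers $L\geq|\log\lambda|^{100}$.
\end{enumerate}

\subsection{Scales and resonant sets}

Let $C_0$ be as in Theorem~\ref{thm:improve}, and let $s$ be the least integer with $(3/2)^s\geq100d$. Put
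\[
 c:=\frac1{4800C_0^2},\qquad b_0:=\frac c{2C_0},\qquad q_1:=4(3d+1)2^s,\qquad q_0:=2^sq_1,
\]
and define
\[
 R_0:=\lfloor|\log\lambda|\rfloor,\qquad R_{k+1}:=\lceil R_k^{3/2}\rceil,\qquad\eps_k:=e^{-c^{k+1}R_k},\qquad\Gamma_k:=\eps_k^{-1/C_0},\qquad\mu_k:=\frac{\log\Gamma_k}{3R_k}=\frac{c^{k+1}}{3C_0}.
\]
The numerical inequalities in this section hold for all $k$ once $R_0$ is large enough in terms of $d$, and this determines $\lambda_0$. In particular, since $\log R_k\geq(3/2)^k\log R_0$, there is $C_2=C_2(d)$ with
\begin{equation}\label{eqn:scales}
 (\log R_k)^{-C_2}\leq\mu_k\leq\tfrac16\qquad\text{and}\qquad R_k^{9/10}\leq\log\Gamma_k\leq\log(1/\eps_k)\leq R_k/3 .
\end{equation}

We define random sets $\cB_0\supset\cB_1\supset\cdots$ of \emph{resonant} sites. Let $\cB_0=\cdots=\cB_s:=\{x\colon\gap(h_x)<\lambda^{b_0}\}$. For $k\geq s$ put $L:=R_{k+1}$, and say that $x\in\cB_k$ is \emph{removed} if
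\begin{enumerate}[label=(\alph*)]
\item $\cB_k\cap B(x,L)\subset B(x,4R_k)$;
\item $|\cB_{k-s}\cap B(x,L)|\leq L^{1/20}$;
\item $B(x,L)$ has no soft mode.
\end{enumerate}
The set $\cB_{k+1}$ consists of the sites of $\cB_k$ that are not removed.

\begin{lem}\label{lem:prob}
The numbers $p_k:=\sup_x\P[x\in\cB_k]$ satisfy $p_k\leq R_0^{-q_1(7/4)^k}$. In particular, $R_k^np_k\to0$ for every $n$.
\end{lem}
\begin{proof}
For $k\leq s$ this follows from (H2). By induction, the event $[x\in\cB_k]$ depends only on the terms supported in $B(x,2R_k)$. Such events are therefore independent for sites at mutual distance greater than $4R_k$.

Let $k\geq s$. We have $(8R_{k-s}+1)^d\leq L^{1/40}$ by the choice of $s$. So if (b) fails, then $B(x,L)$ contains at least $L^{1/40}$ sites of $\cB_{k-s}$ at mutual distance greater than $4R_{k-s}$. Considering the failure of (a), (b) and (c) in turn, we get
\[
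 p_{k+1}\leq(2L+1)^dp_k^2+\big((2L+1)^dp_{k-s}\big)^{\lceil L^{1/40}\rceil}+e^{-(\log L)^2}.
\]
Now $R_0^{(3/2)^{k+1}}\leq L$ and $2L+1\leq R_0^{3(3/2)^k}$. By the inductive hypothesis and the choice of $q_1$, the first term is at most $R_0^{-1-q_1(7/4)^{k+1}}$ and the second is at most $2^{-L^{1/40}}$. The last two terms together are then at most $2\exp(-(9/4)^{k+1}(\log R_0)^2)$, which closes the induction.
\end{proof}

\subsection{Induction on scales}

We fix an outcome for which the bounds in (H1) hold. Given a circuit $\alpha$ of range $r\geq R_0$, we split $\alpha(H)=H_0+H_1$, where $H_0$ consists of the images of the terms of diameter at most $r$. Then
\begin{equation}\label{eqn:split}
 H_0\text{ has range at most }3r,\qquad\|H_0\|_0\leq2(2r+1)^d,\qquad\|H_1\|_{1/6}\leq(2r+1)^de^{-r/2}\leq e^{-r/3}.
\end{equation}

\begin{prop}\label{prop:induction}
For each $k\geq0$ the following hold.
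\begin{enumerate}[label=(\arabic*)]
\item There is a circuit $\alpha_k$ of range $R_k$ such that every $z$ with $\dist(z,\cB_k)>R_k$ is $(R_k,\Gamma_k^{-1},\eps_k)$-cold for $\alpha_k(H)$.
\item For each integer $\rho\in[3C_0R_k,3C_0R_{k+1}]$ there is a circuit $\alpha_{k,\rho}$ of range $2C_0\rho$ such that every $z$ with $\dist(z,\cB_k)>5\rho$ is $(2\rho,\eps_k^{1/4},e^{-\mu_k\rho/2})$-cold for $\alpha_{k,\rho}(H)$.
\end{enumerate}
\end{prop}
\begin{proof}
Statement (1) implies (2). Indeed, by (\ref{eqn:scales}) and (\ref{eqn:split}), Theorem~\ref{thm:improve} applies to $\alpha_k(H)$ with $R=3R_k$ and $\Gamma=\Gamma_k$, and we set $\alpha_{k,\rho}:=\beta\circ\alpha_k$. For $k=0$, statement (1) holds with $\alpha_0=\mathrm{id}$ by Example~\ref{exmp:reset}, since $\lambda^{b_0}\geq2/\Gamma_0$ and $2\lambda\leq\eps_0$.

Assume both statements up to $k$, and put
\[
 L:=R_{k+1},\quad\rho:=\Big\lfloor\frac L{100C_0}\Big\rfloor,\quad r:=2C_0\rho,\quad\alpha:=\alpha_{k,\rho},\quad\delta:=e^{-\mu_k\rho/4},\quad\Gamma:=2e^{L^{5/6}}.
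\]
Then $L/100\leq r\leq L/50$, and $\delta\leq\eps_{k+1}^2$ by the choice of $c$. Among the removed sites choose a maximal set of \emph{centers} at mutual distance greater than $L$. (There are none if $k<s$.) By (a), every removed site is within distance $4R_k\leq\rho$ of a center.

Fix a center $x$ and let $Z=Z_x:=B(x,6\rho)$. By (a), the sites of $Z^{3r}\setminus Z$ have distance greater than $5\rho$ from $\cB_k$. Since $\Gamma^{-1}\leq\eps_k^{1/4}$, Proposition~\ref{prop:fill} applies to the splitting (\ref{eqn:split}) of $\alpha(H)$, with $R=3r$ and with these $\Gamma$ and $\delta$.\\

\noindent\textbf{Claim:} $\gap(K_Z)\geq\Gamma^{-1}$.

Suppose not. We will construct a soft mode in $\Lambda:=B(x,L)$, contradicting (c). Let $M_\Lambda$ act on $\cH_{B(x,2L)}$ through $\alpha$, and let $G\in M_\Lambda$ be as in Definition~\ref{def:soft}. Apply Proposition~\ref{prop:fill}.(1) to the image under $\alpha$ of the terms of $H_\Lambda$ of diameter at most $r$. The omitted terms have total norm at most $|\Lambda|e^{-r}$. We therefore obtain unit vectors with
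\[
 \ip{\psi_i}{G\psi_i}\leq\Gamma^{-1}+O(\delta^2)+2|\Lambda|e^{-r}\leq e^{-L^{5/6}}.
\]
The contraction $a:=\alpha^{-1}(\kb{\phi_1}{\phi_0})\in M_{B(x,L/4)}$ satisfies $a\psi_0=\psi_1$ and $a^*\psi_0=0$. Its support is too large, and we shrink it using the circuits from earlier scales.

Let $j\in\{k,k-s\}$, and let $a$ be any contraction in $M_X$, where $X\subset B(x,L/4)$. Put $F:=X^{R_j}\setminus\cB_j^{R_j}$ and $p:=\alpha_j^{-1}(P_F)$. Compressing $\alpha_j(a)$ by $P_F$ shows that $pap=a'p=pa'$ for a contraction
\begin{equation}\label{eqn:shrink}
 a'\in M_{X'},\qquad X':=(X^{2R_j}\cap\cB_j)^{2R_j}.
\end{equation}
For $y\in F$, apply $\alpha_j^{-1}$ to the cooling inequality at $y$ given by (1). The resulting column is supported in $B(x,L/2)$. Replacing $H$ by $G$ thus costs at most $2|\Lambda|e^{-L/2}\leq\eps_j$, and Lemma~\ref{lem:vector} gives
\[
 \|(1-p)\psi_i\|\leq2|\Lambda|\Gamma_j\big((2\eps_j)^{1/2}+\|G\psi_i\|\big)\leq\tfrac1{100}.
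\]
The last inequality uses three facts. First, $L$ is at most a fixed power of $R_j$, while $\Gamma_j\eps_j^{1/2}\leq\exp(-R_j^{9/10})$. Second, $\Gamma_j\leq\exp(L^{2/3})$. Third, $\|G\psi_i\|^2\leq4|\Lambda|\exp(-L^{5/6})$. It follows that
\[
 \|a'\psi_0-\psi_1\|\leq\|a\psi_0-\psi_1\|+\tfrac3{100}\qquad\text{and}\qquad\|a'^*\psi_0\|\leq\|a^*\psi_0\|+\tfrac2{100}.
\]

Apply this first with $j=k$. By (\ref{eqn:shrink}) and (a), the new operator is supported in $B(x,6R_k)$. Then apply it with $j=k-s$. The resulting support $Y$ has $\diam Y\leq20R_k\leq L^{7/10}$, and (b) gives $|Y|\leq L^{1/20}(4R_{k-s}+1)^d\leq L^{1/10}$. We have found a soft mode, so the claim holds.\\

By Proposition~\ref{prop:fill}.(2), for each center there is now a column over $M_{Z^{6r}}$ with $\|A\|\leq1$ and
\begin{equation}\label{eqn:filled}
 \cL_A(\alpha(H))+\Gamma_{k+1}^{-1}(q+A^*A)\leq\eps_{k+1}.
\end{equation}
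Here we used $\delta\leq\eps_{k+1}^2$, and $\Gamma^{C_1}\leq\Gamma_{k+1}$ from (\ref{eqn:scales}). For each center choose a gate $U\in M_Z$ with $U\xi_Z=\phi_0$. These gates form a layer $\beta'$ of width $12\rho$. Define $\alpha_{k+1}:=\beta'\circ\alpha$, which is a circuit of range $L$.

Let $\dist(z,\cB_{k+1})>L$. If $z\in Z_x$ for a center $x$, apply $\beta'$ to (\ref{eqn:filled}) and use $\beta'(q)=Q_{Z_x}\geq Q_z$. Otherwise $\beta'(Q_z)=Q_z$, and $z$ has distance greater than $5\rho$ from every removed site, hence from $\cB_k$. In this case apply $\beta'$ to the inequality given by (2). Either way $z$ is $(L,\Gamma_{k+1}^{-1},\eps_{k+1})$-cold for $\alpha_{k+1}(H)$.
\end{proof}

\subsection{Properties of the ground state}

\begin{thm}[{Theorem~\ref{thmx:C}}]\label{thm:main}
Let $H$ be a random interaction satisfying (H1)--(H3). There are a constant $C=C(d)$ and random variables $r_x$, with $\sup_x\E[r_x^n]<\infty$ for every $n$, such that the following hold.
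\begin{enumerate}[label=(\arabic*)]
\item Almost surely there are circuits $\alpha^{(r)}$ of range $r\in\mathbb N$ such that every ground state $\Psi$ satisfies
\begin{equation}\label{eqn:main}
 \big|\Psi(ab)-\ip{\xi}{\alpha^{(r)}(a)\xi}\Psi(b)\big|\leq|X|\,e^{-r/(\log r)^C}\|a\|\|b\|
\end{equation}
whenever $r\geq\max_{x\in X}r_x$, $a\in M_X$, and $b$ is supported outside $X^{2r}$.
\item Almost surely the ground state is unique, and it clusters as in Theorem~\ref{thmx:A}.(2).
\item There is a constant $C'$ such that $\E[S(\Psi|_{M_\Lambda})]\leq C'|\partial\Lambda|$ for all finite $\Lambda$.
\end{enumerate}
\end{thm}
\begin{proof}
\textbf{(1):} For an integer $r\geq6C_0^2R_0$, put $\rho:=\lfloor r/(2C_0)\rfloor$, let $k=k(r)$ be maximal with $3C_0R_k\leq\rho$, and set $\alpha^{(r)}:=\alpha_{k,\rho}$. Let $r_x\geq6C_0^2R_0$ be the least integer such that $\dist(x,\cB_{k(r)})>2r$ for all $r\geq r_x$. Since $r\leq R_{k(r)}^2$, Lemma~\ref{lem:prob} shows that
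\[
 \P[r_x>t]\leq\sum_{r\geq t}(4r+1)^dp_{k(r)}
\]
decays faster than every power of $t$, uniformly in $x$.

Let $r\geq\max_{x\in X}r_x$ and write $\alpha:=\alpha^{(r)}$. The state $\Psi\circ\alpha^{-1}$ is a ground state of $\alpha(H)$, and Proposition~\ref{prop:induction}.(2) applies to every site of $X^r$. By (\ref{eqn:gs}), the projection $p:=\alpha^{-1}(P_{X^r})$ satisfies
\[
 \Psi(1-p)\leq|X^r|\,\eps_k^{-1/4}e^{-\mu_k\rho/2}\leq|X^r|\,e^{-\mu_k\rho/4}.
\]
Now $\alpha(a)\in M_{X^r}$ and $\alpha(b)$ is supported outside $X^r$, so $pabp=\ip\xi{\alpha(a)\xi}\,pbp$. The left side of (\ref{eqn:main}) is therefore at most $4\Psi(1-p)^{1/2}\|a\|\|b\|$, and (\ref{eqn:main}) follows from (\ref{eqn:scales}).\\

\noindent\textbf{(2):} Taking $b=1$ and $r\to\infty$ in (\ref{eqn:main}) determines $\Psi(a)$, so the ground state is unique. It is then the weak* limit of the normalized ground state projections of $H_{B(0,n)}$, and in particular it is measurable. For $a\in M_X$ and $b\in M_Y$, compare (\ref{eqn:main}) with its special case $b=1$, taking the largest $r$ with $2r<\dist(X,Y)$. This gives the clustering estimate after we increase $C$ and multiply $r_x$ by a constant.\\

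\noindent\textbf{(3):} Let $S_k$ be the entropy of the restriction of $\Psi\circ\alpha_k^{-1}$ to $M_\Lambda$. By Lemma~\ref{lem:prob} and the Borel--Cantelli lemma, almost surely $\dist(\Lambda,\cB_k)>R_k$ for all large $k$. Then (\ref{eqn:gs}) shows that these restrictions converge to the pure state $\xi_\Lambda$, so $S_k\to0$.

Put $L:=R_{k+1}$. The circuit $\alpha_{k+1}\circ\alpha_k^{-1}$ consists of $9^d$ layers whose gates satisfy $\|U-1\|\leq\eps_k^{1/4}$, followed by the layer $\beta'$. All of these gates have diameter at most $L$. A gate with support $X$ can change the entropy in $\Lambda$ only if $X$ meets both $\Lambda$ and its complement. Each layer has at most $(2L+1)^d|\partial\Lambda|$ such gates, and $\beta'$ has at most $|\cB_k\cap(\partial\Lambda)^{2L}|$.

Such a gate leaves the state on $\Lambda\setminus X$ unchanged. So it changes the entropy by the same amount as it changes the conditional entropy of $\Lambda\cap X$ given $\Lambda\setminus X$. This amount is always at most $2|X|\log m$. If the gate changes the state by $t\leq\frac12$ in trace norm, the Alicki--Fannes inequality \cite{AF} bounds it by $4t|X|\log m+2h_2(t)$, where $h_2$ is the binary entropy. For the first $9^d$ layers we have $t\leq2\eps_k^{1/4}$. Hence, with $C''=C''(d,m)$,
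\[
 |S_{k+1}-S_k|\leq C''L^{2d}\eps_k^{1/8}|\partial\Lambda|+C''L^d\,|\cB_k\cap(\partial\Lambda)^{2L}|.
\]
Sum over $k$ and take expectations. The resulting series converges by (\ref{eqn:scales}) and Lemma~\ref{lem:prob}.
\end{proof}

\section{Application to Spin Systems in a Random Field}\label{sec:app}

In this section $m=2$ and $h_x=\omega_x\sigma_x^3$, where the $\omega_x\in[-1,1]$ are i.i.d.\ with density at most $\kappa$. Then $\P[\gap(h_x)<\lambda^{b_0}]\leq\kappa\lambda^{b_0}$, so (H2) holds for small $\lambda$. To verify (H3), we fix $\Lambda=B(x,L)$ with $L\geq|\log\lambda|^{100}$, let $G$ be as in Definition~\ref{def:soft}, and put $\eta:=e^{-L^{5/6}}$. Constants denoted $C$ may now depend on the fixed parameters of the model, but not on $L$ or $\lambda$.

\subsection{Observables coupled to the disorder}

The following lemma is a version of the concavity argument of Aizenman and Wehr \cite{AW90} and of the isolation lemma of \cite{MVV}.

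\begin{lem}\label{lem:isolate}
Let $K_0$ and $a$ be self-adjoint matrices with $\|a\|\leq1$, and let $t$ be a real random variable with density at most $\kappa'$. Let $E(t)$ be the lowest eigenvalue of $K_0+ta$. For $\eta'>0$, let $w(t)$ be the diameter of the set
\[
 \{\varphi(a)\colon\varphi\text{ is a state with }\varphi(K_0+ta)\leq E(t)+\eta'\}.
\]
Then $\E[w(t)]\leq4(\kappa'\eta')^{1/2}$.
\end{lem}
\begin{proof}
For such a state and any $\theta>0$ one has $E(t\pm\theta)\leq E(t)+\eta'\pm\theta\varphi(a)$. Hence
\[
 \theta w(t)\leq\big(2E(t)-E(t+\theta)-E(t-\theta)\big)+2\eta' .
\]
The function $E$ is concave and $1$-Lipschitz. So the expression in parentheses is nonnegative, and its integral over $\mathbb R$ is at most $2\theta^2$. Thus $\E[w(t)]\leq2\kappa'\theta+2\eta'/\theta$, and we take $\theta=(\eta'/\kappa')^{1/2}$.
\end{proof}

\begin{thm}[{Theorem~\ref{thmx:B}}]\label{thm:generic}
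For all sufficiently small $\lambda$, uniformly in $V$, the random interaction (\ref{eqn:generic}) satisfies (H1)--(H3).
\end{thm}
\begin{proof}
There are at most $(3(2\ell+1)^d)^n\leq e^{2dn(1+\ell)}$ Pauli strings with $|X_p|=n$ and $\diam X_p=\ell$ through a given site. Since $K\geq2d+3$, the last sum in (\ref{eqn:generic}) has $\|\cdot\|_1$-norm at most $\lambda^K$, and (H1) follows.

Suppose that $\Lambda$ has a soft mode. Then $\|a^*\psi_1\|\geq|\ip{\psi_1}{a\psi_0}|\geq\frac9{10}$, so the expectations of $aa^*$ in $\psi_0$ and $\psi_1$ differ by more than $\frac12$. Expand $aa^*$ in Pauli strings. The coefficients have modulus at most one, so some $p$ with $X_p\subset Y$ has expectations that differ by at least $\frac124^{-|Y|}$.

For each of the at most $(4|\Lambda|)^{L^{1/10}}$ strings that can occur in this way, the coefficient of $p$ in the last sum of (\ref{eqn:generic}) has density at most $\exp(CL^{4/5})$. Apply Lemma~\ref{lem:isolate} conditionally on all the other random variables, and then Markov's inequality and a union bound. The probability of a soft mode is at most $\exp(CL^{4/5})\,\eta^{1/2}$. Since $\frac45<\frac56$, this proves (H3) for small $\lambda$.
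\end{proof}

\subsection{The XXZ model}

For the model (\ref{eqn:xxz}), only the observables $\sigma_x^3$ are coupled to the disorder. We use them to fix the magnetization, and then use the positivity of the ground state in that sector. The path argument below is of the kind used for Markov chains in \cite{DS}.

\begin{thm}[{Theorem~\ref{thmx:A}}]\label{thm:xxz}
Let $H$ be given by (\ref{eqn:xxz}), with $J\neq0$ sufficiently small, and put $\lambda:=2de(2+|\Delta|)|J|$.
\begin{enumerate}[label=(\arabic*)]
\item $H$ satisfies (H1)--(H3).
\item Suppose that the support of $\omega_0$ contains an interval $[-\omega_*,\omega_*]$ with $\omega_*\geq2\cdot3^d\lambda$. Then almost surely the ground state has no spectral gap. That is, there is no $g>0$ such that
\begin{equation}\label{eqn:gap}
 \Psi(a^*[H,a])\geq g\big(\Psi(a^*a)-|\Psi(a)|^2\big)\qquad\text{for all local }a .
\end{equation}
\end{enumerate}
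\end{thm}

For $J=0$ the ground state is a product state, and Theorem~\ref{thmx:A} is immediate.

\begin{proof}
\textbf{(1):} Hypothesis (H1) holds by the choice of $\lambda$. Conjugation by $\sigma^3$ on the odd sublattice preserves each algebra $M_Y$ and reverses the sign of the off-diagonal part of $G$ in the basis of spin configurations. So we may assume that the off-diagonal matrix elements of $G$ equal $-2|J|$ between configurations $\tau\sim\tau'$ that differ by exchanging two neighboring spins, and vanish otherwise.

The operator $G$ commutes with $N:=\sum_{y\in\Lambda}\sigma_y^3$. Apply Lemma~\ref{lem:isolate} to each $\sigma_y^3$, with $\eta'=\eta^{1/2}$. Outside an event of probability at most $4|\Lambda|\kappa^{1/2}\eta^{1/4}\leq e^{-(\log L)^2}$, the values $\varphi(N)$ for states with $\varphi(G)\leq\eta^{1/2}$ differ by at most $1$. Distinct eigenvalues of $N$ differ by at least $2$. Hence $G\geq\eta^{1/2}$ on every eigenspace of $N$ except one, which we call $\mathcal K$. We show that in this case there is no soft mode.

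By the Perron--Frobenius theorem, there is $\psi\in\mathcal K$ with $G\psi=0$ and $\psi(\tau)>0$ for all configurations $\tau$ in $\mathcal K$. The eigenvalue equation reads $G_{\tau\tau}\psi(\tau)=2|J|\sum_{\tau'\sim\tau}\psi(\tau')$. It implies that
\begin{equation}\label{eqn:harnack}
 \psi(\tau')\leq\Theta\psi(\tau)\quad\text{for }\tau'\sim\tau,\qquad\text{where }\Theta:=2|\Lambda|/|J| ,
\end{equation}
and that, for every function $f$ of the configuration,
\begin{equation}\label{eqn:dirichlet}
 \ip{f\psi}{Gf\psi}=2|J|\sum_{\{\tau,\tau'\}\colon\tau\sim\tau'}\psi(\tau)\psi(\tau')\,|f(\tau)-f(\tau')|^2 .
\end{equation}

Let $Y$ be as in Definition~\ref{def:soft}. Call two configurations in $\mathcal K$ equivalent if they agree outside $Y$. Let $\Pi\in M_\Lambda$ be the projection onto the span of the restrictions of $\psi$ to the equivalence classes. These restrictions are orthogonal, and elements of $M_Y$ have no matrix elements between distinct classes. So $\Pi a\Pi$ is normal for every $a\in M_Y$.

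Two equivalent configurations differ by at most $|Y|$ transpositions of sites in $Y$. They are therefore joined by a simple path of at most $n:=\lfloor2dL^{4/5}\rfloor$ exchanges of neighboring spins. Choose a representative $\bar\tau$ in each class, and such a path from each $\tau$ to its representative. Then
\[
 \|(1-\Pi)f\psi\|^2\leq\sum_\tau\psi(\tau)^2|f(\tau)-f(\bar\tau)|^2\leq\frac{n\,\Theta^{2n}(d|\Lambda|+1)^n}{2|J|}\ip{f\psi}{Gf\psi}.
\]
The second inequality uses the Cauchy--Schwarz inequality along each path, (\ref{eqn:harnack}), (\ref{eqn:dirichlet}), and the fact that a given step lies on the paths of at most $(d|\Lambda|+1)^n$ configurations.

Since $|\log\lambda|\leq L^{1/100}$, the constant on the right is at most $\exp(CL^{81/100})\leq\eta^{-1/2}$. Combining this with the bound on the other eigenspaces of $N$, we get $1-\Pi\leq\eta^{-1/2}G$ in $M_\Lambda$. The vectors of a soft mode would then satisfy $\|(1-\Pi)\psi_i\|\leq\eta^{1/4}$, so that
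\[
 \|\Pi a\Pi\psi_0\|\geq\tfrac9{10}-2\eta^{1/4}\qquad\text{and}\qquad\|\Pi a^*\Pi\psi_0\|\leq\tfrac1{10}+\eta^{1/4}.
\]
This contradicts the normality of $\Pi a\Pi$, and (H3) follows.\\

\noindent\textbf{(2):} For $|t|\leq\omega_*$, let $H^t$ be the interaction (\ref{eqn:xxz}) with field $t$ at the origin and $\omega_*$ elsewhere. In this part $\xi$ is the vector with all spins down. Subtract a constant from each term so that it annihilates $\xi$. On $\cH$, the operator $H^t$ then commutes with the number operator $\mathcal N:=\sum_yQ_y$, and its bond terms add up to an operator between $-2\lambda\mathcal N$ and $2\lambda\mathcal N$. The bottom $e(t)$ of the spectrum of $H^t$ on $\xi^\perp$ is continuous in $t$, and $e(-\omega_*)<0<e(\omega_*)$. Fix $t$ with $e(t)=0$, so that $H^t\geq0$.

Almost surely, some sequence of translates of the random field converges pointwise to the field of $H^t$. Suppose that (\ref{eqn:gap}) holds. Then a weak* limit point $\Phi$ of the corresponding translates of $\Psi$ satisfies (\ref{eqn:gap}) for $H^t$.

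Let $y\neq0$, and let $a$ be the spin lowering operator at $y$. Its commutator with the bond terms has norm at most $2\lambda$ and vanishes on the range of $P_{B(y,1)}$. Hence (\ref{eqn:gap}) gives $2\omega_*\Phi(Q_y)\leq2\lambda\,\Phi(Q_y)^{1/2}\Phi(Q_{B(y,1)})^{1/2}$, and so
\[
 \Phi(Q_y)\leq\tfrac12\max_{z\in B(y,1)}\Phi(Q_z).
\]
Thus $\Phi(Q_y)\leq2^{-|y|}$. As this is summable, $\Phi$ is given by a density matrix $\varrho$ on $\cH$.

Let $u\in\cH$ be a unit vector of finite support. Sum (\ref{eqn:gap}) over $a=\kb u{e_i}$, where $(e_i)$ is an orthonormal basis of $\cH_{B(0,n)}$, and let $n\to\infty$. The bonds that cross the boundary contribute nothing in the limit, because $\Phi(Q_y)$ decays exponentially. Since $H^t\geq0$, we obtain
\[
 \ip u{H^tu}\geq\ip u{H^tu}-\operatorname{Tr}(\varrho H^t)\geq g\,(1-\|\varrho u\|^2).
\]
Taking $u=\xi$ shows that $\varrho=\kb\xi\xi$. Taking $u\perp\xi$ then gives $e(t)\geq g$, a contradiction.
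\end{proof}

\begin{rmk}
The end of the proof of part (1) applies to any interaction if $\Pi$ is the projection onto a nondegenerate ground state of $H_\Lambda$. So (H3) follows from the weak Wegner estimate $\P[\gap(H_{B(x,L)})<e^{-L^{4/5}}]\leq e^{-(\log L)^2}$ for $L\geq|\log\lambda|^{100}$. An estimate of this kind is all that is needed to extend conclusions (1)--(3) of Theorem~\ref{thmx:A} to any other weak short-range interaction.$\hfill\blacksquare$
\end{rmk}

\end{document}
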